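\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\jp}[1]{\langle#1\rangle}
\newcommand{\normm}[1]{{\vert\kern-0.25ex\vert\kern-0.25ex\vert #1\vert\kern-0.25ex\vert\kern-0.25ex\vert}}
\newcommand{\cc}{\mathsf c}
\newcommand{\sn}{\mathsf s}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

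\title[Sharp regularization for the Boltzmann equation]{Sharp regularization for the non-cutoff Boltzmann equation: polynomial tails and optimality of the Gevrey index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spatially inhomogeneous Boltzmann equation for Maxwellian molecules and hard potentials, with an angular singularity of order $2s$. We prove that every smooth solution which avoids vacuum and decays faster than any power of the velocity lies, at positive times, in the Gevrey class of index $\max\{1,\frac1{2s}\}$. Neither smallness nor Gaussian decay is assumed. In particular, the conditional $C^\infty$ estimates of Imbert and Silvestre improve to analytic or Gevrey estimates. We also prove that this index is optimal for the nonlinear equation near equilibrium, for every such cross-section. For Maxwellian molecules and $s>\frac12$, this disproves the expected ultra-analytic smoothing effect.
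\end{abstract}

\maketitle

\section{Introduction and main results}

The fractional heat equation $\partial_tg+(-\Delta)^sg=0$ sends rough data into the Gevrey class of index $\frac1{2s}$. Without angular cutoff, the Boltzmann collision operator acts on the velocity variable much like $(-\Delta_v)^s$, see \cite{ADVW}, and free transport passes this diffusion on to the space variable. It is natural to ask which solutions of the Boltzmann equation inherit a Gevrey smoothing effect, and what the best index is. This paper addresses both questions for Maxwellian molecules and hard potentials.

We consider
\begin{equation}\label{B}
\partial_tF+v\cdot\partial_xF=Q(F,F),\qquad x\in\T^3,\ v\in\R^3,
\end{equation}
where
\[
Q(G,F)=\int_{\R^3}\int_{\mathbb S^2}B(v-v_*,\sigma)\,(G'_*F'-G_*F)\,d\sigma\,dv_* .
\]
Primes and stars indicate evaluation at $v_*$ and at
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
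\]
Let $\theta$ be the angle between $v-v_*$ and $\sigma$. We assume that $B$ is supported in $0\le\theta\le\pi/2$, and that there
\begin{equation}\label{kernel}
B=|v-v_*|^\gamma b(\cos\theta),\qquad \sin\theta\,b(\cos\theta)\approx\theta^{-1-2s},\qquad \gamma\ge0,\quad 0<s<1 .
\end{equation}
Throughout the paper,
\[
\tau=\max\Big\{1,\frac1{2s}\Big\}.
\]

We first recall what is known. For the spatially homogeneous equation with Maxwellian molecules, Barbaroux, Hundertmark, Ried and Vugalter \cite{BHRV} obtained the index $\frac1{2s}$. In the inhomogeneous case, Duan, Li and Liu \cite{DLL} reached the index $1+\frac1{2s}$ for the small perturbations of a Maxwellian constructed in \cite{DLSS}, and conjectured that $\frac1{2s}$ is the true index. Chen, Li and Xu \cite{CLX} proved that these solutions have index $\tau$. They argued from model equations that $\tau$ is optimal when $\gamma>0$ or $s\le\frac12$. For $\gamma=0$ and $s>\frac12$ they expected the ultra-analytic index $\frac1{2s}$, and left this open. Li, Liu and Wang \cite{LLW} then refined the radius of regularity in the same perturbative setting.

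Far from equilibrium, He, Ji and Li \cite{HJL} proved analytic or Gevrey smoothing for local solutions with Gaussian decay. Their theorem concerns soft potentials, and they note that the method also applies to $0\le\gamma\le1$; see also \cite{LLX} for local well-posedness with hard potentials. On the other hand, Imbert and Silvestre \cite{IS} showed that bounds on the mass, energy and entropy densities imply $C^\infty$ estimates. Their estimates give only polynomial decay in $v$, so the Gevrey results above do not apply to them.

\subsection{Notations and function spaces}
We write $(\cdot,\cdot)$ and $\norm\cdot$ for the inner product and norm of $L^2_v$, and $\norm h_q=\norm{\jp v^qh}$ with $\jp v=(1+|v|^2)^{1/2}$. The variables dual to $(x,v)$ are $(m,\eta)$. The space $\mathcal S$ consists of the smooth functions on $\T^3\times\R^3$ whose derivatives all decay faster than any power of $v$. A function $g$ belongs to the Gevrey class $G^r$ if, for some $C$,
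\[
\norm{\partial_x^\alpha\partial_v^\beta g}_{L^2_{x,v}}\le C^{|\alpha|+|\beta|+1}[(|\alpha|+|\beta|)!]^r\qquad\text{for all }\alpha,\beta .
\]
The class is analytic for $r=1$ and ultra-analytic for $r<1$.

Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. For $F=\mu+\sqrt\mu f$, equation \eqref{B} becomes
\begin{equation}\label{pert}
\partial_tf+v\cdot\partial_xf+\cL f=\Gamma(f,f),\qquad f|_{t=0}=f_0,
\end{equation}
with $\Gamma(g,h)=\mu^{-1/2}Q(\sqrt\mu g,\sqrt\mu h)$ and $\cL f=-\Gamma(\sqrt\mu,f)-\Gamma(f,\sqrt\mu)$. As in \cite{DLSS,CLX}, the data are measured by
\[
\norm{f_0}_{L^1_mL^2_v}=\sum_{m\in\mathbb Z^3}\norm{\hat f_0(m,\cdot)} .
\]

\subsection{Statement of the main results}

\begin{theorem}\label{thm1}
Assume \eqref{kernel}. There is $\ell_0$, depending only on $B$, with the following property. Let $\ell\ge\ell_0$ and $0<T\le1$. Let $F\in C^1([0,T];\mathcal S)$ be a nonnegative solution of \eqref{B} such that, on $[0,T]$,
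\begin{equation}\label{hyp}
\int_{\R^3}F\,dv\ge m_0>0,\qquad \sum_{|\alpha|+|\beta|\le3}|\partial_x^\alpha\partial_v^\beta F|\le M\jp v^{-3\ell}.
\end{equation}
Then, for all $\alpha,\beta$ and $0<t\le T$,
\begin{equation}\label{main}
t^{(1+\frac1{2s})|\alpha|+\frac1{2s}|\beta|}\,\norm{\jp v^\ell\partial_x^\alpha\partial_v^\beta F(t)}_{L^2_{x,v}}\le C^{|\alpha|+|\beta|+1}[(|\alpha|+|\beta|)!]^\tau ,
\end{equation}
where $C$ depends only on $B,\ell,m_0$ and $M$.
\end{theorem}

The second condition in \eqref{hyp} always holds for some $M$; it only records what the constant depends on. The powers of $t$ are those of the fractional Kolmogorov equation, obtained in \cite{LLW} for small perturbations of $\mu$.

\begin{corollary}\label{cor}
Assume \eqref{kernel} and $\gamma+2s\le2$. Let $F$ be a nonnegative, smooth, rapidly decaying solution of \eqref{B} on $(0,T)$, $T\le\infty$, in the sense of \cite[Definition 2.1]{IS}. Suppose that, for all $(t,x)$,
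\begin{equation}\label{hydro}
0<m_0\le\int F\,dv\le M_0,\qquad\int F|v|^2dv\le E_0,\qquad\int F\log F\,dv\le H_0 .
\end{equation}
If $\gamma=0$, suppose also that the initial datum $F_0$ satisfies $\sup\jp v^rF_0<\infty$ for every $r$. Then for all $t_0>0$, $q\ge0$ and all $\alpha,\beta$,
\[
\sup_{t_0\le t<T}\norm{\jp v^q\partial_x^\alpha\partial_v^\beta F(t)}_{L^2_{x,v}}\le C^{|\alpha|+|\beta|+1}[(|\alpha|+|\beta|)!]^\tau .
\]
The constant depends only on $t_0,q,B$, the constants in \eqref{hydro} and, if $\gamma=0$, the decay of $F_0$. It does not depend on $T$.
\end{corollary}

\subsection{Sharpness of the Gevrey index}
The next theorem concerns the Boltzmann equation itself, with the data used in \cite{CLX}. Let $\cC_\delta$ be the set of real $f_0$ with
\[
\norm{f_0}_{L^1_mL^2_v}\le\delta,\qquad \mu+\sqrt\mu f_0\ge0 .
\]
When $s\le\frac12$ we further require $f_0$ to be independent of $x$. The set $\cC_\delta$ is closed and convex, so it is a Baire space.

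\begin{theorem}\label{thm2}
Assume \eqref{kernel}, and let $T>0$ and $t\in(0,T]$. If $\delta=\delta(B,T)$ is small enough, then for all $f_0\in\cC_\delta$ outside a meagre set, the solution of \eqref{pert} satisfies
\[
f(t)\notin G^r\qquad\text{for every }r<\tau .
\]
If $\gamma>0$ or $s\le\frac12$, the same holds for $F(t)=\mu+\sqrt\mu f(t)$.
\end{theorem}

So the index in \cite{CLX} is optimal for every cross-section \eqref{kernel}. In particular, for $s>\frac12$ the conjectured index $\frac1{2s}$ is false, even for Maxwellian molecules. This is in contrast with the homogeneous result of \cite{BHRV}, and the proof shows that the obstruction lies in the $x$ variable. The conclusion holds for all rational $t$ at once. By restarting the solution at a positive time, it therefore also holds for some analytic data.

\begin{remark}
We point out three limitations. Soft potentials are not treated. Theorem \ref{thm1} estimates $F$ with polynomial weights, and its constant involves three derivatives of $F$, so it does not replace the Gaussian estimates of \cite{CLX,LLW} near $t=0$ for rough data. Finally, when $\gamma=0$ and $s>\frac12$ we prove optimality for $f$, the unknown of \cite{CLX}, but not for $F$.
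\end{remark}

\subsection{Difficulties and methods}
For Theorem \ref{thm1} we differentiate along the time-dependent vector fields of Chen, Li and Xu \cite{CLX}, rescaled to the length of the time interval. The difficulty is a loss of moments. The sharp upper bounds for $Q$ in \cite{GS2,He} involve the norm $\norm h_{\gamma/2+s}$, which the dissipation does not control \cite{He}. A Gaussian weight can absorb this loss, as in \cite{HJL}. A polynomial weight cannot, because the loss recurs with each derivative. We remove the loss. For fixed $v_*$, the collision operator is diagonalized by the Mellin transform and spherical harmonics centred at $v_*$, and its symbol is controlled by its real part. Bobylev's formula then compares different centres. The polynomial weight is handled by a Povzner-type expansion, in the spirit of \cite{AMSY}.

For Theorem \ref{thm2}, Baire's theorem and holomorphic dependence on the data reduce the problem to the linearized semigroup. For $s>\frac12$ the model operator $inv_1+(-\Delta_v)^s$ has no eigenvalues, and its semigroup decays like $e^{-cn^{2s}}$. We show that $inv_1+\cL$ behaves differently: it has an eigenvalue with real part at most $n(\log n)^C$. To find it we bound the trace of the semigroup from below at a very short time and apply Lidskii's theorem. Traces were used in a similar way to disprove analytic hypoellipticity by Chanillo, Helffer and Laptev \cite{CHL}.

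\subsection{Arrangement of the paper}
Section \ref{s2} contains the unweighted collision estimates, and Section \ref{s3} the commutator estimates with polynomial weights. Theorem \ref{thm1} and Corollary \ref{cor} are proved in Section \ref{s4}. Theorem \ref{thm2} is proved in Section \ref{s5} for $s\le\frac12$ and in Section \ref{s6} for $s>\frac12$.

\section{Preliminaries}\label{s2}

In Sections \ref{s2}--\ref{s4} all functions are smooth and rapidly decaying, and we take them real. Put
\[
u=v-v_*,\qquad\cc=\cos\tfrac\theta2,\qquad\sn=\sin\tfrac\theta2,\qquad\sigma=\cos\theta\,\frac u{|u|}+\sin\theta\,\omega,\quad\omega\perp u .
\]
Singular integrals in $\sigma$ are computed by integrating in $\omega$ first. We use the weak form
\[
(Q(g,h),\phi)=\iiint B\,g_*h\,(\phi'-\phi)\,d\sigma\,dv_*\,dv .
\]
The vectors $v'-v_*$ and $v'-v$ are orthogonal, with lengths $\cc|u|$ and $\sn|u|$. Polar coordinates centred at $v_*$ or at $v$ give the changes of variables of \cite{ADVW}: for $\psi=\psi(\theta)$,
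\begin{align}
\iint\psi B\,g(v')\,d\sigma\,dv&=\int\psi b\,\cc^{-3-\gamma}d\sigma\int|u|^\gamma g(v)\,dv,\label{reg}\\
\iint\psi B\,g(v')\,d\sigma\,dv_*&=\int\psi b\,\sn^{-3-\gamma}d\sigma\int|u|^\gamma g(v_*)\,dv_* .\label{sing}
\end{align}
For $a\in\R^3$, with $v'$ computed from $v_*=a$, define
\[
D_a^\gamma(h)=\iint b\,|v-a|^\gamma|h'-h|^2d\sigma\,dv,\qquad D_a=D_a^0,\qquad \mathcal E_F(h)=\int F(a)D^\gamma_a(h)\,da .
\]
Our dissipation norm is
\[
\norm h_\cD=\norm{\jp v^{\gamma/2}h}_\cH,\qquad\text{where}\quad\norm h_\cH^2=\norm h_{H^s}^2+D_0(h).
\]
It controls $\norm h_{H^s}$ and $\norm h_{\gamma/2}$. By the mean value theorem,
\begin{equation}\label{ptw}
\norm h_\cD\le C\sup\jp v^{3+\gamma/2}(|h|+|\nabla h|).
\end{equation}

\begin{lemma}\label{sector}
For $v_*=a$,
\[
\Big|\iint b\,h(\phi'-\phi)\,d\sigma\,dv\Big|\le C\big(D_a(h)+\norm h^2\big)^{1/2}\big(D_a(\phi)+\norm\phi^2\big)^{1/2}.
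\]
Moreover, $D_0(h)\ge cj^{2s}\norm h^2$ if $h$ contains only spherical harmonics of degree at least $j\ge1$.
\end{lemma}

\begin{proof}
By translation we may take $a=0$. Expand $|v|^{3/2}\phi(v)$ in spherical harmonics of degree $l$, and take the Fourier transform in $\log|v|$, with dual variable $\rho$. This is unitary on $L^2_v$. We have $|v'|=\cc|v|$, and the angle between $v$ and $v'$ is $\theta/2$. By the Funk--Hecke formula, the mean of $\phi'$ over $\omega$ becomes multiplication by $\cc^{-3/2+i\rho}P_l(\cc)$, where $P_l$ is the Legendre polynomial. Set
\[
\mathfrak m(\rho,l)=\int b\,\big(1-\cc^{i\rho}P_l(\cc)\big)d\sigma .
\]
The operator $\phi\mapsto\int b(\phi'-\phi)d\sigma$ has multiplier $-\mathfrak m+O(1)$. The quadratic form $D_0$ has multiplier
\[
\int b\,\Big[(\cc^{-3/2}-1)^2+2\cc^{-3/2}\big(1-\re\cc^{i\rho}P_l(\cc)\big)\Big]d\sigma\ \ge\ 2\re\mathfrak m\ \ge\ 0 .
\]
Let $N=|\rho|+l^2$. Since $|1-\cc^{i\rho}P_l(\cc)|\le C\min\{1,N\theta^2\}$, we have $|\mathfrak m|\le C(1+N^s)$.

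Now let $N\ge1$ and $\epsilon/2\le\theta\sqrt N\le\epsilon$, with $\epsilon$ a small absolute constant. From $P_l(x)=1-\frac{l(l+1)}2(1-x)+O(l^4(1-x)^2)$ we get
\[
0\le P_l(\cc)\le1-cl^2\theta^2,\qquad0\le\cos(\rho\log\cc)\le1-c\rho^2\theta^4 .
\]
One of $l^2$ and $|\rho|$ is at least $N/2$. Hence $1-\re\cc^{i\rho}P_l(\cc)\ge c$ for these angles, and $\re\mathfrak m\ge cN^s$. This proves the second assertion. It also gives $|\mathfrak m|\le C(1+\re\mathfrak m)$, and the first assertion follows by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{centres}
We have $D_a(h)\le C\jp a^2\norm h_\cH^2$. If $U\subset\{|a|\le R\}$ is a ball of radius $r_0$, then
\[
\norm h_\cH^2\le C_{R,r_0}\Big(\int_UD_a(h)\,da+\norm h^2\Big).
\]
\end{lemma}

\begin{proof}
Let $\xi^\pm=(\xi\pm|\xi|\sigma)/2$, and let $\theta$ now be the angle between $\xi$ and $\sigma$. The Fourier identity of \cite{ADVW}, applied to a Dirac mass at $a$, reads
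\[
D_a(h)=(2\pi)^{-3}\iint b\,\big|\hat h(\xi)-e^{-ia\cdot\xi^-}\hat h(\xi^+)\big|^2d\sigma\,d\xi .
\]
Put $I_z=(2\pi)^{-3}\iint b\,|e^{-iz\cdot\xi^-}-1|^2|\hat h(\xi^+)|^2d\sigma\,d\xi$. The triangle inequality gives
\begin{equation}\label{tri}
\big|D_a(h)^{1/2}-D_{a'}(h)^{1/2}\big|\le I_{a-a'}^{1/2}\le D_a(h)^{1/2}+D_{a'}(h)^{1/2}.
\end{equation}
We have $|\xi^-|=\tan(\theta/2)|\xi^+|$, and the change of variables $\xi\mapsto\xi^+$ costs a factor $\cc^{-3}\approx1$. Therefore
\[
I_z\le C\int|\hat h(\xi)|^2\int b\min\{1,\theta^2|z|^2|\xi|^2\}\,d\sigma\,d\xi\le C|z|^{2s}\norm h_{H^s}^2 .
\]
With \eqref{tri} this proves the first assertion, and also
\[
D_0(h)\le2D_a(h)+C|a|^{2s}\norm h_{H^s}^2 .
\]
Next, $\iint_{U\times U}|e^{-i(a-a')\cdot\xi^-}-1|^2da\,da'\ge c\min\{1,|\xi^-|^2\}$. Hence
\[
\iint_{U\times U}I_{a-a'}\,da\,da'\ge c\norm h_{H^s}^2-C\norm h^2 .
\]
By \eqref{tri}, the left side is at most $C\int_UD_a(h)\,da$. The last two displays give the second assertion.
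\end{proof}

We now include the kinetic factor. Write $h_a=|v-a|^{\gamma/2}h$.

\begin{proposition}\label{unw}
For $v_*=a$,
\begin{gather}
D_a^\gamma(h)+\norm{h_a}^2\le C\jp a^{\gamma+4}\norm h_\cD^2,\label{up1}\\
\Big|\iint B\,h(\phi'-\phi)\,d\sigma\,dv\Big|\le C\jp a^{\gamma+4}\norm h_\cD\norm\phi_\cD .\label{up2}
\end{gather}
If $F\ge0$, and $F\ge c_1$ on a ball of radius $4r_0$ contained in $\{|v|\le R\}$, then
\begin{equation}\label{low}
\norm h_\cD^2\le C_{c_1,r_0,R}\big(\mathcal E_F(h)+\norm h_{\gamma/2}^2\big).
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $|\chi|+|v-a||\nabla\chi|\le K$. The segment $[v,v']$ has length $\sn|u|$ and stays at distance at least $\cc|u|$ from $a$. So $|\chi'-\chi|\le CK\theta$, and
\begin{equation}\label{mult}
D_a(\chi h)\le CK^2\big(D_a(h)+\norm h^2\big).
\end{equation}
Also, $|u|^{\gamma/2}(h'-h)=h_a'-h_a+(\cc^{-\gamma/2}-1)h_a'$. By \eqref{reg}, this implies
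\begin{equation}\label{equiv}
D_a^\gamma(h)+\norm{h_a}^2\approx D_a(h_a)+\norm{h_a}^2 .
\end{equation}
The function $\chi=|v-a|^{\gamma/2}\jp v^{-\gamma/2}$ satisfies the condition for \eqref{mult} with $K=C\jp a^{1+\gamma/2}$. Applying \eqref{mult} to $\jp v^{\gamma/2}h$ and using Lemma \ref{centres}, we get \eqref{up1}. The integral in \eqref{up2} equals
\[
\iint b\,h_a(\phi_a'-\phi_a)+\iint b\,(\cc^{-\gamma/2}-1)h_a\phi_a' .
\]
So \eqref{up2} follows from Lemma \ref{sector}, \eqref{equiv} and \eqref{up1}.

For \eqref{low}, choose two balls $U_1,U_2$ of radius $r_0$ inside the given ball, with centres at distance $6r_0$. Choose a smooth partition of unity $1=\chi_1+\chi_2$, with $\chi_1$ compactly supported, such that $\chi_j$ vanishes within distance $r_0$ of $U_j$. For $a\in U_j$, the function $\chi=\chi_j\jp v^{\gamma/2}|v-a|^{-\gamma/2}$ satisfies the condition for \eqref{mult} with $K\le C$. Since $\chi h_a=\chi_j\jp v^{\gamma/2}h$, Lemma \ref{centres}, \eqref{mult} and \eqref{equiv} give
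\[
\norm{\chi_j\jp v^{\gamma/2}h}_\cH^2\le C\int_{U_j}D_a^\gamma(h)\,da+C\norm h_{\gamma/2}^2 .
\]
Summing over $j$ proves \eqref{low}.
\end{proof}

\section{Commutator estimates with polynomial weights}\label{s3}

Let $\ell\ge\gamma+6$. We write
\[
w=\jp v^\ell,\qquad\tilde h=wh,\qquad\nu_h=|h|*|\cdot|^\gamma .
\]
Constants may now depend on $\ell$, except where they are displayed explicitly.

\begin{lemma}\label{expand}
Let $q\ge4$ and $Z=|u|\,v_*\cdot\omega$. Then $|Z|\le\jp v\jp{v_*}$, and
\[
\jp{v'}^q=\cc^q\jp v^q+q\,\cc^{q-1}\sn\,\jp v^{q-2}Z+R_q,\qquad
|R_q|\le C_q\sn^2\jp v^{q-2}\jp{v_*}^2+3\sn^q\jp{v_*}^q .
\]
\end{lemma}

\begin{proof}
Since $\omega\perp u$, we have $|Z|\le|u\times v_*|=|v\times v_*|$. A direct computation gives
\[
\jp{v'}^2=\cc^2\jp v^2+2\cc\sn Z+\sn^2\jp{v_*}^2=\jp v^2(\cc^2+2\cc yz+z^2),
\]
where $z=\sn\jp{v_*}/\jp v$ and $y=Z/(\jp v\jp{v_*})\in[-1,1]$. If $z\le q$, apply Taylor's formula in $z$. If $z\ge q$, use $(\cc+z)^q\le3z^q$ and $\cc^q+qz\le2z^2$.
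\end{proof}

\begin{proposition}\label{tril}
Let $\epsilon_\ell=\int b\,\sn^{\ell-(3+\gamma)/2}d\sigma$. Then
\begin{equation}\label{t1}
|(Q(g,h),w^2\phi)|\le C\norm{\tilde g}\,\norm{\tilde h}_\cD\norm{\tilde\phi}_\cD+3\epsilon_\ell\Big(\int\nu_h\tilde g^2\Big)^{1/2}\Big(\int\nu_h\tilde\phi^2\Big)^{1/2}.
\end{equation}
In particular,
\begin{equation}\label{t2}
|(Q(g,h),w^2\phi)|\le C\big(\norm{\tilde g}\,\norm{\tilde h}_\cD+\norm{\tilde g}_\cD\norm{\tilde h}\big)\norm{\tilde\phi}_\cD .
\end{equation}
\end{proposition}

\begin{proof}
We have
\[
(Q(g,h),w^2\phi)=\iiint Bg_*\tilde h(\tilde\phi'-\tilde\phi)+\iiint Bg_*h(w'-w)\tilde\phi' .
\]
Since $\int|g|\jp v^{\gamma+4}dv\le C\norm{\tilde g}$, estimate \eqref{up2} bounds the first integral by $C\norm{\tilde g}\norm{\tilde h}_\cD\norm{\tilde\phi}_\cD$. In the second integral we expand $w'-w$ by Lemma \ref{expand}. There are three contributions.

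The term $(\cc^\ell-1)w$ and the first part of the bound for $R_\ell$ are at most $C\theta^2w\jp{v_*}^2$. By the Cauchy--Schwarz inequality and \eqref{reg}, they contribute at most
\[
C\int|g(a)|\jp a^2\norm{\tilde h_a}\,\norm{\tilde\phi_a}\,da\le C\norm{\tilde g}\,\norm{\tilde h}_{\gamma/2}\norm{\tilde\phi}_{\gamma/2}.
\]

The term containing $Z$ is odd in $\omega$, so there we may replace $\tilde\phi'$ by $\tilde\phi'-\tilde\phi$. As $\int b\,\theta^2d\sigma<\infty$, estimate \eqref{up1} shows that it contributes at most
\[
C\int|g(a)|\jp a\norm{\tilde h_a}\,D_a^\gamma(\tilde\phi)^{1/2}da\le C\norm{\tilde g}\,\norm{\tilde h}_{\gamma/2}\norm{\tilde\phi}_\cD .
\]

The remaining contribution is at most $3\iiint B\,\sn^\ell|\tilde g_*||h||\tilde\phi'|$. For fixed $\theta$, apply the Cauchy--Schwarz inequality with the weight $|u|^\gamma|h|$, and then \eqref{sing}. This gives the last term of \eqref{t1}.

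Finally, $\nu_h\le C\norm{\tilde h}\jp v^\gamma$, so \eqref{t1} implies \eqref{t2}.
\end{proof}

Set $\kappa_\ell=\int b(1-\cc^{2\ell})d\sigma$ and $C_b=\int b(\cc^{-3-\gamma}-1)d\sigma$. As $\ell\to\infty$, $\kappa_\ell$ increases to infinity and $\epsilon_\ell$ decreases. We fix $\ell_0\ge\gamma+6$ so that
\begin{equation}\label{l0}
\tfrac12\kappa_\ell\ge\tfrac12C_b+3\epsilon_\ell+1\qquad\text{for }\ell\ge\ell_0 .
\end{equation}
Until the end of Section \ref{s4}, we take $\ell\ge\ell_0$ and $F$ as in Theorem \ref{thm1}. Constants may also depend on $m_0$ and $M$.

\begin{proposition}\label{coer}
For every $(t,x)$,
\[
\big(Q(F,h)+Q(h,F),w^2h\big)\le-c\norm{\tilde h}_\cD^2+C\norm{\tilde h}^2 .
\]
\end{proposition}

\begin{proof}
By \eqref{hyp}, $F(t,x,\cdot)\ge c$ at some point of a fixed ball. By the gradient bound, the same holds on a ball of fixed radius around that point. So \eqref{low} applies, and $\nu_F\ge c\jp v^\gamma$.

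Let $\mathcal I=\iiint BF_*w'^2(h'-h)^2$. We use the identity
\[
2h(w'^2h'-w^2h)=-w'^2(h'-h)^2+(w'^2-w^2)h^2+(\tilde h'^2-\tilde h^2).
\]
By \eqref{reg}, the last term integrates against $BF_*$ to $C_b\int\nu_F\tilde h^2$. Lemma \ref{expand} with $q=2\ell$ gives
\[
\int b(w'^2-w^2)d\sigma\le-\kappa_\ell w^2+C\jp v^{2\ell-2}\jp{v_*}^{2\ell}.
\]
Since $\int F\jp v^{2\ell+\gamma}dv\le C$, we obtain
\[
(Q(F,h),w^2h)\le-\tfrac12\mathcal I-\tfrac12(\kappa_\ell-C_b)\int\nu_F\tilde h^2+C\norm{\tilde h}_{\gamma/2-1}^2 .
\]
By \eqref{t1} and \eqref{ptw},
\[
|(Q(h,F),w^2h)|\le C\norm{\tilde h}\,\norm{\tilde h}_\cD+3\epsilon_\ell\int\nu_F\tilde h^2 .
\]
In view of \eqref{l0}, the sum of the two is at most
\[
-\tfrac12\mathcal I-c\norm{\tilde h}_{\gamma/2}^2+C\norm{\tilde h}_{\gamma/2-1}^2+C\norm{\tilde h}\,\norm{\tilde h}_\cD .
\]
Now $\tilde h'-\tilde h=w'(h'-h)+(w'-w)h$, and $|w'-w|\le C\theta w\jp{v_*}^\ell$. Thus $\mathcal E_F(\tilde h)\le2\mathcal I+C\norm{\tilde h}_{\gamma/2}^2$, and \eqref{low} gives
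\[
\norm{\tilde h}_\cD^2\le C\big(\mathcal I+\norm{\tilde h}_{\gamma/2}^2\big).
\]
We conclude by Young's inequality and the bound $\norm{\tilde h}_{\gamma/2-1}\le\epsilon\norm{\tilde h}_{\gamma/2}+C_\epsilon\norm{\tilde h}$.
\end{proof}

We next include the space variable. As in \cite{HJL}, we give different weights to different orders of derivatives. For a small $\varrho>0$, define the Hilbert norms
\[
\norm h_X^2=\sum_{|\alpha|\le2}\varrho^{2|\alpha|}\int_{\T^3}\norm{\partial_x^\alpha\tilde h}^2dx,\qquad
\norm h_Y^2=\sum_{|\alpha|\le2}\varrho^{2|\alpha|}\int_{\T^3}\norm{\partial_x^\alpha\tilde h}_\cD^2\,dx .
\]

\begin{corollary}\label{XY}
If $\varrho$ is fixed small enough, then
\begin{align}
\big(Q(F,h)+Q(h,F),h\big)_X&\le-c\norm h_Y^2+C\norm h_X^2,\label{lin}\\
|(Q(g,h),\phi)_X|&\le C\big(\norm g_X\norm h_Y+\norm g_Y\norm h_X\big)\norm\phi_Y .\label{nonlin}
\end{align}
\end{corollary}

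\begin{proof}
Apply Leibniz's formula in $x$ to the left side of \eqref{lin}. The terms with no derivative on $F$ are covered by Proposition \ref{coer}. In each remaining term, one of the two factors $h$ carries fewer than $|\alpha|$ derivatives. By \eqref{t2}, \eqref{ptw} and \eqref{hyp}, these terms add up to at most $C\varrho\norm h_Y^2$, with $C$ independent of $\varrho$. They are absorbed for small $\varrho$.

Estimate \eqref{nonlin} follows from \eqref{t2} and the embeddings $H^2(\T^3)\subset L^\infty$ and $H^1(\T^3)\subset L^4$, which hold for functions with values in a Hilbert space.
\end{proof}

\section{Analytic and Gevrey smoothing effect}\label{s4}

\subsection{Quantitative estimate for directional derivatives}
Put
\[
\eps=T^{\frac1{2s}},\qquad\bar t=t/T,\qquad\delta_1=1/s,\qquad\delta_2=\delta_1+1 .
\]
For $1\le i\le3$ and $j=1,2$, consider the six commuting vector fields
\[
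H_{i,j}=\eps\Big(\bar t^{\,\delta_j}\partial_{v_i}+\frac{T\,\bar t^{\,\delta_j+1}}{\delta_j+1}\partial_{x_i}\Big).
\]
They vanish at $t=0$, and they satisfy
\begin{gather}
[\partial_t+v\cdot\partial_x,\,H_{i,j}]=\frac{\delta_j}T\,\bar t^{\,\delta_j-1}\eps\partial_{v_i},\label{comm}\\
\begin{aligned}
\bar t^{\,\delta_2}\eps\partial_{v_i}&=(\delta_2+1)H_{i,2}-\delta_2\bar tH_{i,1},\\
\bar t^{\,\delta_2+1}\eps T\partial_{x_i}&=\delta_2(\delta_2+1)(\bar tH_{i,1}-H_{i,2}).
\end{aligned}\label{gen}
\end{gather}
For a multi-index $\mathbf k\in\mathbb Z_+^6$, let $H^{\mathbf k}$ be the corresponding product of these fields. Define
\[
N_k=\max_{|\mathbf k|=k}\Big[\sup_{0\le t\le T}\norm{H^{\mathbf k}F}_X+\Big(\int_0^T\norm{H^{\mathbf k}F}_Y^2\,dt\Big)^{1/2}\Big].
\]
Each $N_k$ is finite, because $F\in C^1([0,T];\mathcal S)$. Also $N_0\le C$, by \eqref{hyp} and \eqref{ptw}. No constant below depends on $k$ or $T$.

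\begin{proposition}\label{dir}
There is $A>0$ such that $N_k\le A^{k-1/2}(k!)^\tau(k+1)^{-2}$ for all $k\ge1$.
\end{proposition}

\begin{proof}
\emph{Step 1: the energy inequality.} Let $|\mathbf k|=k\ge1$ and $U=H^{\mathbf k}F$. Since $Q$ commutes with translations in $x$ and $v$,
\begin{multline*}
(\partial_t+v\cdot\partial_x)U=Q(F,U)+Q(U,F)\\
+\sum_{0<\mathbf i<\mathbf k}\binom{\mathbf k}{\mathbf i}Q(H^{\mathbf i}F,H^{\mathbf k-\mathbf i}F)+[\partial_t+v\cdot\partial_x,H^{\mathbf k}]F .
\end{multline*}
By \eqref{comm}, the commutator is a sum of $k$ terms $\delta_jT^{-1}\bar t^{\,\delta_j-1}\eps\partial_{v_i}G$, where $G=H^{\mathbf k'}F$ and $|\mathbf k'|=k-1$.

Take the inner product with $U$ in $X$. Use $U(0)=0$, Corollary \ref{XY} and Gronwall's inequality, together with the identity $\sum_{|\mathbf i|=n}\binom{\mathbf k}{\mathbf i}=\binom kn$. We get
\begin{equation}\label{en}
N_k^2\le CJ+CN_k\sum_{n=1}^{k-1}\binom knN_nN_{k-n},
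\end{equation}
where, with the maximum taken over all such $U$, $G$ and $i$,
\[
J=\max\frac kT\int_0^T\bar t^{\,\delta_1-1}\big|(\eps\partial_{v_i}G,U)_X\big|\,dt .
\]

\emph{Step 2: the commutator.} We abbreviate $|h|_r=\norm{wh}_{H^2_xH^r_v}$. Then $|h|_0\le C\norm h_X$ and $|h|_s\le C\norm h_Y$. Moreover $|\partial_{v_i}h|_{r-1}\le C|h|_r$ for $0\le r\le1$.

Suppose first that $s\ge\frac12$. We have $|(\partial_{v_i}G,U)_X|\le C|G|_{1/2}|U|_{1/2}$, and
\[
|h|_{1/2}\le|h|_s^{\frac1{2s}}|h|_0^{1-\frac1{2s}} .
\]
H\"older's inequality in time gives
\[
J\le Ck\,\eps T^{-1}T^{1-\frac1{2s}}N_{k-1}N_k=CkN_{k-1}N_k .
\]

Suppose next that $s<\frac12$, and put $\Theta=\eps\partial_{v_i}G$. Then
\[
|(\Theta,U)_X|\le C|\Theta|_{-s}|U|_s\le C|\Theta|_{s-1}^{2s}|\Theta|_s^{1-2s}|U|_s .
\]
Here $|\Theta|_{s-1}\le C\eps\norm G_Y$. By \eqref{gen},
\[
\bar t^{\,\delta_2}|\Theta|_s\le C\big(\norm{H_{i,1}G}_Y+\norm{H_{i,2}G}_Y\big).
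\]
Since $\delta_1-1\ge(1-2s)\delta_2$ and $\eps^{2s}=T$, H\"older's inequality gives
\[
J\le CkN_{k-1}^{2s}N_k^{2-2s}.
\]

In both cases, Young's inequality and \eqref{en} yield
\begin{equation}\label{rec}
N_k\le C_1k^\tau N_{k-1}+C_1\sum_{n=1}^{k-1}\binom knN_nN_{k-n}.
\end{equation}

\emph{Step 3: induction.} For $k=1$, \eqref{rec} gives $N_1\le C_1N_0\le A^{1/2}/4$ if $A$ is large. Let $k\ge2$, and assume the bound for all orders from $1$ to $k-1$. Since $\tau\ge1$, we have $\binom kn(n!)^\tau((k-n)!)^\tau\le(k!)^\tau$. Hence
\[
N_k\le C_1(k!)^\tau\Big[\frac{A^{k-3/2}}{k^2}+\sum_{n=1}^{k-1}\frac{A^{k-1}}{(n+1)^2(k-n+1)^2}\Big]\le\frac{C_2A^{k-1}(k!)^\tau}{(k+1)^2}.
\]
It suffices to take $A\ge C_2^2$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm1} and Corollary \ref{cor}}
At $t=T$, formula \eqref{gen} expresses $T^{\frac1{2s}}\partial_{v_i}$ and $T^{1+\frac1{2s}}\partial_{x_i}$ as linear combinations of $H_{i,1}$ and $H_{i,2}$, with coefficients depending only on $s$. So the left side of \eqref{main} at $t=T$ is at most $C^{k+1}N_k$, where $k=|\alpha|+|\beta|$. Proposition \ref{dir} gives \eqref{main} for $t=T$. For $t<T$, apply this result on $[0,t]$. Theorem \ref{thm1} is proved.

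Under the assumptions of Corollary \ref{cor}, \cite[Theorem 1.2]{IS} gives
\[
\sup_{t_0/2\le t<T}\norm{\jp v^qD^kF(t)}_{L^\infty_{x,v}}\le C_{k,q,t_0}
\]
for every $q$ and every derivative $D^k$ in $(t,x,v)$, with the dependence of constants stated in the corollary. The kernels in \cite{IS} are positive on $0<\theta<\pi$. This makes no difference, since $Q(F,F)$ depends only on $b(\cos\theta)+b(-\cos\theta)$. For $t\ge t_0$, apply Theorem \ref{thm1} on $[t-h,t]$, with $h=\min\{1,t_0/2\}$ and $\ell=\max\{q,\ell_0\}$. \qed

\section{Optimality for mild angular singularity}\label{s5}

From now on functions may be complex valued. Let $\cV$ be the completion of the Schwartz space for the triple norm of \cite{AMUXY},
\[
\normm f^2=\mathcal E_\mu(f)+\iiint B\,|f_*|^2\big(\sqrt{\mu'}-\sqrt\mu\big)^2d\sigma\,dv_*\,dv .
\]
The operator $\cL$ is nonnegative and self-adjoint, with form domain $\cV$. We use the following estimates from \cite[Propositions 2.1 and 2.2]{AMUXY} and \cite[Theorem 2.1 and Lemma 2.6]{GS}; the norm of \cite{GS} is equivalent to $\normm\cdot$.
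\begin{gather}
(\cL f,f)+\norm f^2\approx\normm f^2,\label{k1}\\
c\big(\norm f_{H^s}+\norm f_{s+\gamma/2}\big)\le\normm f\le C\norm{\jp v^{s+\gamma/2}f}_{H^s},\label{k2}\\
|(\Gamma(f,g),h)|\le C\norm f\,\normm g\,\normm h,\label{k3}\\
\re(\cL f,\jp v^2f)\ge c\normm{\jp vf}^2-C\norm f^2 .\label{k4}
\end{gather}

\subsection{Reduction to the linearized equation}
This subsection applies to all $s$. When $s\le\frac12$, only the Fourier mode $m=0$ is considered. When $s>\frac12$, multiplication by $v\cdot m$ maps $\cV$ to $\cV^*$, by \eqref{k2}. In both cases $iv\cdot m+\cL$ is given by a closed sectorial form. The solution of $(\partial_t+iv\cdot m+\cL)g=G$ satisfies
\[
\norm g_{C([0,T];L^2_v)}+\norm g_{L^2(0,T;\cV)}\le C_T\big(\norm{g(0)}+\norm G_{L^2(0,T;\cV^*)}\big),
\]
uniformly in $m$.

Sum the left side over $m$ to define a norm. By \eqref{k3} and Minkowski's inequality, the Duhamel term of \eqref{pert} is a bounded bilinear map for this norm. If $\delta$ is small, Picard iteration therefore converges uniformly for complex data with $\norm{f_0}_{L^1_mL^2_v}<6\delta$. Its limit is the unique small solution in this class, which is the one studied in \cite{DLSS,CLX}. Consequently
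\[
S:f_0\mapsto f(t)\in L^2_{x,v}
\]
is bounded and holomorphic on that ball, and $S'(0)$ is the linearized semigroup at time $t$.

Let $\varpi=1$ if $\gamma=0$ and $s>\frac12$, and let $\varpi=\sqrt\mu$ otherwise. Let $\Pi_\lambda$ be the Fourier projection onto $\{|\eta|\ge\lambda\}$ if $s\le\frac12$, and onto $\{|m|\ge\lambda\}$ if $s>\frac12$.

\begin{proposition}\label{red}
If Theorem \ref{thm2} fails at time $t$, then there are $p\in(1/\tau,2)$ and $c,C>0$ such that, for all $\lambda\ge0$, $m$ and $\phi\in L^2_v$,
\begin{equation}\label{linb}
\big\Vert\Pi_\lambda\big(e^{im\cdot x}\,\varpi\,e^{-t(iv\cdot m+\cL)}\phi\big)\big\Vert_{L^2_{x,v}}\le Ce^{-c\lambda^p}\norm\phi .
\end{equation}
\end{proposition}

\begin{proof}
The classes $G^r$ increase with $r$, so only $r\in[\frac12,\tau)$ matters. For such $r$, we have $\mu\in G^r$, and multiplication by $\sqrt\mu$ preserves $G^r$. Thus, if the theorem fails, the set of $f_0\in\cC_\delta$ with $\varpi S(f_0)\in\bigcup_{r<\tau}G^r$ is not meagre. This set is covered by the countably many closed sets
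\[
\big\{f_0\in\cC_\delta:\ \norm{\Pi_\lambda\varpi S(f_0)}_{L^2_{x,v}}\le ke^{-\lambda^p}\text{ for all }\lambda\ge0\big\},
\]
where $k\in\mathbb N$ and $p\in(1/\tau,2)$ is rational. One of them contains a neighbourhood in $\cC_\delta$ of some point $f_*$.

We use the two-constants theorem in the following form. Let $U$ be holomorphic on $\{|\kappa|<2\}$, with values in a Hilbert space and norm at most $1$. If its norm is at most $\zeta$ on $[0,\epsilon]$, then its norm is at most $\zeta^{c(\epsilon)}$ on $\{|\kappa|\le1\}$.

Let $g\in\cC_\delta$. By convexity, $f_*+\kappa(g-f_*)$ lies in the above neighbourhood for $0\le\kappa\le\epsilon$, with $\epsilon$ independent of $g$. Apply the theorem to $\Pi_\lambda\varpi S(f_*+\kappa(g-f_*))$ and take $\kappa=1$. This gives
\[
\norm{\Pi_\lambda\varpi S(g)}_{L^2_{x,v}}\le Ce^{-c\lambda^p}\qquad\text{for all }g\in\cC_\delta .
\]
Now apply the theorem to $\Pi_\lambda\varpi S(\kappa g)$, and use Cauchy's inequality at $\kappa=0$. We get the same bound for $S'(0)g$, with new constants.

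Finally, let $\norm\phi=1$. Then $e^{im\cdot x}\phi$ is a linear combination, with bounded coefficients, of sixteen elements of $\cC_\delta$. They are small fixed multiples of $(1\pm\cos m\cdot x)\phi_j$ and $(1\pm\sin m\cdot x)\phi_j$, where the $\phi_j$ are the positive and negative parts of the real and imaginary parts of $\phi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2} for $s\le\frac12$}
Suppose that \eqref{linb} holds with $m=0$ and $2s<p<2$. Let $\phi=\mu e^{i\lambda v_1}$ with $\lambda\ge1$. By \eqref{k1} and \eqref{k2}, $(\cL\phi,\phi)\le C\lambda^{2s}$. Jensen's inequality for the spectral measure of $\cL$ gives
\[
(e^{-t\cL}\phi,\phi)\ge\norm\phi^2\exp\Big(-t\frac{(\cL\phi,\phi)}{\norm\phi^2}\Big)\ge ce^{-C\lambda^{2s}}.
\]
The left side equals $(\sqrt\mu e^{-t\cL}\phi,\sqrt\mu e^{i\lambda v_1})$. The Fourier transform of the second factor is a Gaussian centred at $\lambda e_1$. Splitting with $\Pi_{\lambda/2}$ and using \eqref{linb}, we bound the left side by $Ce^{-c\lambda^p}+Ce^{-c\lambda^2}$. This is a contradiction for large $\lambda$. \qed

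\section{Optimality for strong angular singularity}\label{s6}

In this section $\frac12<s<1$. For real $n$ we write $A_n=inv_1+\cL$.

\begin{theorem}\label{eig}
There is $C$ such that, for all large $n$, the operator $A_n$ has an eigenfunction $\phi$ with $\norm\phi=1$, whose eigenvalue $z$ satisfies
\[
\re z\le n(\log n)^C .
\]
If $\gamma>0$, one can also arrange that $\norm{\sqrt\mu\phi}\ge\exp(-(\log n)^C)$.
\end{theorem}

This finishes the proof of Theorem \ref{thm2}. Indeed, take this $\phi$ in \eqref{linb}, with $m=(n,0,0)$ and $\lambda=n$. We obtain $e^{-t\re z}\norm{\varpi\phi}\le Ce^{-cn^p}$ with $p>1$, which is false for large $n$.

\subsection{A trace criterion}
We write $\norm\cdot_{\rm tr}$ for the trace norm, and refer to \cite{Simon} for the standard facts on trace ideals.

\begin{lemma}\label{trace}
Restrict all operators to a closed subspace of $L^2_v$ which reduces $\cL$ and $v_1$. Then, for $0<t\le\frac12$ and all $n$,
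\begin{equation}\label{trn}
\norm{e^{-tA_n}}_{\rm tr}\le\tr e^{-t\cL}\le Ct^{-3/s}.
\end{equation}
If $|\tr e^{-tA_n}|\ge c_1t$ for one such $t$, then $A_n$ has an eigenvalue $z$ with $\re z\le Ct^{-1}\log(1/t)$. Here $C$ depends only on $B$ and $c_1$.
\end{lemma}

\begin{proof}
By \eqref{k1} and \eqref{k2}, $\cL+1\ge c(\jp{D_v}^{2s}+\jp v^{2s})$. So $\cL$ and $A_n$ have compact resolvents. The min-max principle and the Golden--Thompson inequality give the second bound in \eqref{trn}.

Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $\cL$. Consider $k$ independent solutions of $\partial_tf+A_nf=0$. Let $\Delta$ be their Gram determinant, and $P$ the orthogonal projection onto their span. Since $inv_1$ is skew,
\[
\Delta'=-2\tr(P\cL P)\,\Delta\le-2(\lambda_1+\dots+\lambda_k)\Delta .
\]
Hence the product of the $k$ largest singular values of $e^{-tA_n}$ is at most $e^{-t(\lambda_1+\dots+\lambda_k)}$, for every $k$. This majorization implies the first bound in \eqref{trn}.

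Let $R$ be the spectral radius of $e^{-tA_n/2}$. Lidskii's theorem and Weyl's inequality give
\[
c_1t\le|\tr e^{-tA_n}|\le R\,\norm{e^{-tA_n/2}}_{\rm tr}\le CRt^{-3/s}.
\]
Since the semigroup is compact, $R=e^{-t\re z/2}$ for some eigenvalue $z$ of $A_n$. The claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{eig} for hard potentials}
Let $\gamma>0$. The idea is that a large angular momentum confines the velocity, so that transport has little effect over a short time.

Let $E_j$ be the space of functions which are multiplied by $e^{ij\alpha}$ under the rotation of angle $\alpha$ about the $v_1$ axis. It reduces $\cL$ and $v_1$, and we work in $E_j$ throughout. Put $\Lambda=j^{2s}$, with $j$ large. Functions in $E_j$ contain only spherical harmonics of degree at least $j$. By \eqref{k2}, \eqref{low} with $F=\mu$, and Lemma \ref{sector},
\begin{equation}\label{conf}
\normm f^2\ge c\norm f_\cD^2\ge c\Lambda\norm f_{\gamma/2}^2\qquad(f\in E_j).
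\end{equation}

\emph{Step 1: confinement.} Let $f(t)=e^{-tA_\kappa}f_0$, with $\kappa\in\R$, $\norm{f_0}\le1$ and $\norm{f_0}_1<\infty$. Then $\norm{f(t)}\le1$. Put $y=\norm{f(t)}_1^2$. Use \eqref{k4}, then \eqref{conf} for $\jp vf$, and then H\"older's inequality. For large $\Lambda$ this gives
\[
y'\le-c\Lambda\norm f_{1+\gamma/2}^2\le-c\Lambda y^{1+\gamma/2}.
\]
Integrating, and using density, we get the operator bound
\begin{equation}\label{mom}
\norm{v_1e^{-tA_\kappa}}\le C(\Lambda t)^{-1/\gamma},
\end{equation}
uniformly in $\kappa$.

\emph{Step 2: the trace without transport.} Let $\mathcal Z(t)=\tr e^{-t\cL}$, and fix $t=1/\Lambda$. Consider the test function $\chi(v)e^{ij\varphi}$, where $\varphi$ is the azimuth and $\chi\in C_c^\infty$ is axisymmetric and vanishes near the axis. By \eqref{k1} and \eqref{k2}, it shows that the lowest eigenvalue of $\cL$ in $E_j$ is at most $C\Lambda$. Hence $\mathcal Z(t)\ge c$.

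Let $\epsilon=1/\log\Lambda$. By the convexity of $\log\mathcal Z$ and \eqref{trn},
\begin{equation}\label{dbl}
\mathcal Z((1-\epsilon)t)\le\mathcal Z(t)\Big(\frac{\mathcal Z(t/2)}{\mathcal Z(t)}\Big)^{2\epsilon}\le C\mathcal Z(t).
\end{equation}

\emph{Step 3: the trace with transport.} Since $2s>1$, the operator $v_1$ is form bounded by $\cL$ with relative bound zero. So $e^{-tA_\kappa}$ is holomorphic in $\kappa$, with values in the trace class. By Duhamel's formula and cyclicity,
\[
\frac d{d\kappa}\tr e^{-tA_\kappa}=-it\tr(v_1e^{-tA_\kappa}).
\]
For real $\kappa$, estimates \eqref{mom}, \eqref{trn} and \eqref{dbl} give
\[
|\tr(v_1e^{-tA_\kappa})|\le\norm{v_1e^{-\epsilon tA_\kappa}}\,\norm{e^{-(1-\epsilon)tA_\kappa}}_{\rm tr}\le C(\log\Lambda)^{1/\gamma}\mathcal Z(t).
\]
Choose $j$ so that $\Lambda\approx n(\log n)^{1+1/\gamma}$, and integrate over $0\le\kappa\le n$. We find
\[
|\tr e^{-tA_n}-\mathcal Z(t)|\le\frac C{\log n}\mathcal Z(t).
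\]
Thus $|\tr e^{-tA_n}|\ge c$ for large $n$. Lemma \ref{trace} provides a normalized eigenfunction $\phi\in E_j$ with $\re z\le C\Lambda\log\Lambda$.

Since $\re z=(\cL\phi,\phi)$, estimates \eqref{k1} and \eqref{conf} give $\norm\phi_{\gamma/2}^2\le C\log n$. At least half of the mass of $|\phi|^2$ therefore lies in $\{|v|\le(C\log n)^{1/\gamma}\}$. This gives the lower bound for $\norm{\sqrt\mu\phi}$. \qed

\subsection{Proof of Theorem \ref{eig} for Maxwellian molecules}
Let $\gamma=0$. There is no confinement now, and we use positivity in Fourier variables instead. Write
\[
\cL=\cL_1-K,\qquad\cL_1f=-\Gamma(\sqrt\mu,f),\qquad Kf=\Gamma(f,\sqrt\mu),
\]
and put $A'_n=inv_1+\cL_1$.

\emph{Step 1: $K$ has positive trace.} Write $\widehat{\sqrt\mu f}(\xi)=e^{-|\xi|^2/2}U(\xi)$. By Bobylev's formula \cite{Bob}, $\cL_1$ and $K$ act on $U$ as
\[
U\mapsto\int b\,\big(U(\xi)-U(\xi^+)\big)d\sigma,\qquad U\mapsto\int b\,\big(U(\xi^-)-U(0)\big)d\sigma .
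\]
The polynomials $|\xi|^{2k+l}Y_l(\xi/|\xi|)$, with $Y_l$ a spherical harmonic of degree $l$, correspond to an orthogonal basis of Hermite functions of degree $2k+l$. They are eigenfunctions of both operators. For $(k,l)=(0,0)$ both eigenvalues are zero. Otherwise the eigenvalues of $\cL_1$ and $K$ are, respectively,
\[
\int b\,\big(1-\cc^{2k+l}P_l(\cc)\big)d\sigma\ \ge\ c(2k+l)^s\qquad\text{and}\qquad\int b\,\sn^{2k+l}P_l(\sn)\,d\sigma .
\]
The latter are $O(2^{-k-l/2})$, so $K$ is of trace class. Recall that
\[
\sum_{l\ge0}(2l+1)r^lP_l(x)=\frac{1-r^2}{(1-2rx+r^2)^{3/2}} .
\]
Taking $r=x=\sn$ and summing over $k$, we obtain
\[
\tr K=\int b\,(\cc^{-3}-1)\,d\sigma>0 .
\]
By continuity, we can fix $a>0$ with $\re\tr(Ke^{-iav_1})>0$. From now on $t=a/n$.

Duhamel's formula reads
\[
e^{-tA_n}-e^{-tA_n'}=t\int_0^1e^{-(1-\vartheta)tA_n}Ke^{-\vartheta tA'_n}\,d\vartheta .
\]
In particular $e^{-tA'_n}$ is of trace class. We have $tA_n=iav_1+t\cL$ and $tA'_n=iav_1+t\cL_1$. So, as $n\to\infty$, the contractions $e^{-\vartheta tA_n}$ and $e^{-\vartheta tA_n'}$ converge strongly to $e^{-i\vartheta av_1}$; it is enough to check this on Schwartz functions, by Duhamel's formula. Since $K$ is of trace class,
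\begin{equation}\label{diff}
\tr e^{-tA_n}-\tr e^{-tA'_n}=t\big(\tr(Ke^{-iav_1})+o(1)\big).
\end{equation}

\emph{Step 2: $\tr e^{-tA'_n}\ge0$.} Let $\mathcal P$ be the set of bounded operators $W$ on $L^2_v$ of the form
\[
\widehat{\sqrt\mu\,Wf}(\xi)=\int\widehat{\sqrt\mu f}(\eta)\,\pi(\xi,d\eta),
\]
where $\pi$ is a nonnegative kernel of bounded total mass. This set is closed under products, and contains $e^{-irv_1}$ for every real $r$.

Let $\cL_1^{\theta_0}$ be defined as $\cL_1$, but with $b$ restricted to $\theta\ge\theta_0$. It is a constant minus the element of $\mathcal P$ given by
\[
\widehat{\sqrt\mu f}\mapsto\int_{\theta\ge\theta_0}b\,e^{-|\xi^-|^2/2}\,\widehat{\sqrt\mu f}(\xi^+)\,d\sigma .
\]
Summing the exponential series, we see that $e^{-r\cL_1^{\theta_0}}\in\mathcal P$ for $r\ge0$. These operators are diagonal in the basis above, and converge strongly to $e^{-r\cL_1}$ as $\theta_0\to0$. Since $s>\frac12$, the lower bound on the eigenvalues shows that $v_1$ is $\cL_1$-bounded with relative bound zero. So Trotter's product formula applies, and $e^{-tA'_n}$ is an iterated strong limit of elements of $\mathcal P$.

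For $0<\alpha<1$, let $P_\alpha$ be the Mehler operator, which acts by $U(\xi)\mapsto U(\alpha\xi)$. It is self-adjoint and Hilbert--Schmidt, and it tends strongly to the identity as $\alpha\to1$. Its kernel $k_y(v)$ satisfies
\[
\widehat{\sqrt\mu\,k_y}(\eta)=\sqrt{\mu(y)}\,e^{-i\alpha y\cdot\eta-(1-\alpha^2)|\eta|^2/2}.
\]
For $W\in\mathcal P$, Fourier inversion gives
\begin{align*}
(Wk_y,k_y)&=(P_\alpha Wk_y)(y)\\
&=(2\pi)^{-3}\iint e^{iy\cdot(\xi-\alpha\eta)}e^{-(1-\alpha^2)(|\xi|^2+|\eta|^2)/2}\,\pi(\alpha\xi,d\eta)\,d\xi .
\end{align*}
This is the Fourier transform of a finite nonnegative measure, so it is a positive definite function of $y$. Positive definiteness passes to strong limits of $W$, and hence holds for $W=e^{-tA'_n}$. The function is continuous, and it is integrable because it is bounded by $\norm{k_y}^2$. Its integral is therefore nonnegative:
\[
\tr\big(P_\alpha e^{-tA'_n}P_\alpha\big)=\int\big(e^{-tA'_n}k_y,k_y\big)\,dy\ge0 .
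\]
Letting $\alpha\to1$ gives $\tr e^{-tA'_n}\ge0$.

\emph{Step 3: conclusion.} By \eqref{diff} and Step 2, $\re\tr e^{-tA_n}\ge ct$ for large $n$. Since $t=a/n$, Lemma \ref{trace} gives an eigenvalue with $\re z\le Cn\log n$. This proves Theorem \ref{eig}, and with it Theorem \ref{thm2}. \qed

\end{document}
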